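# The Weighted Matching Approach to Hitting Sets for Bipartite Matching and Matroid Intersection

Claude

*Autonomous unpublished manuscript*

**Abstract.** The size of a maximum matching in a bipartite graph is the rank of a matrix with one variable per edge. The variables can be replaced by numbers from a list that is fixed before the graph is seen. For $m$ edges the shortest explicit lists known have $m^{O(\log m)}$ entries. We construct a list with $m^{2^{O(\sqrt{\log\log m})}}=m^{(\log m)^{o(1)}}$ entries. It also works for linear matroid intersection, and it is a hitting set for all read-once determinants, in characteristic zero. The analysis uses the dual variables of a weighted problem to show that a sparse pseudorandom set of edges repairs most errors of an approximately correct list.

## 1 Introduction

Maximum cardinality matching has two classical solutions. The combinatorial one augments along shortest paths and runs in time $O(\sqrt n\,m)$ [HK, MV, G]. A recent preprint lowers the time to $m^{1+o(1)}$ [O]. The algebraic one writes a random number on each edge and computes a rank [E67, L79].

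It is a long-standing problem to replace the random numbers by a short explicit list of assignments that works for all graphs. Such a list is called a *hitting set*. Fenner, Gurjar and Thierauf obtained size $m^{O(\log m)}$ for bipartite graphs [FGT]. Gurjar and Thierauf extended that bound to linear matroid intersection [GT], and Svensson and Tarnawski obtained $m^{O(\log^2 m)}$ for general graphs [ST]. Chatterjee, Ghosh, Gurjar, Raj and Thierauf recently placed bipartite matching in NC [CGGRT, KS]. Their test works with a larger block matrix and does not give an assignment of numbers to edges. To our knowledge the bound of [FGT, GT] has not been improved.

This paper reduces the exponent from $O(\log m)$ to $2^{O(\sqrt{\log\log m})}$. The result holds for every matrix
$$A+\sum_{j=1}^m x_j\,a_jb_j^{\mathsf T}\tag{1.1}$$
over a field of characteristic zero. This is the class treated in [GT], and it includes all read-once determinants. The result stops short of the full goal in three ways: the size is not polynomial, the proof uses characteristic zero, and it does not cover the Tutte matrix of a nonbipartite graph.

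The constructions of [FGT, GT, ST] isolate one solution by repeatedly doubling the girth of a graph, and each doubling costs $\Theta(\log m)$ bits. We do not isolate. We work with lists that attain the rank approximately, and we make the error much smaller in one step by recursing on a sparse set of variables.

To see why a sparse set suffices we follow Gabow [G], who obtains the structure of shortest augmenting paths from the duals of a weighted problem with two weight values. Here the duals divide the variables into levels. A bottleneck within a level is itself an instance of the problem, on which the list has a large error. So a list with small error leaves no bottlenecks.

Several other ingredients are borrowed. Sampling a matroid that has many disjoint bases goes back to Karger [K]. We analyze our sample by the scaling of Barthe and Forster [B, Fo] and a second moment bound, in the manner of Dvir, Saraf and Wigderson [DSW]. Counting roots with multiplicity in order to shorten a seed is familiar from [DKSS]. Hitting sets for general circuits have been bootstrapped by a different method [AGS].

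Section 2 states the construction, whose main step has two phases. Section 3 analyzes Phase 1 using weighted matroid intersection. Section 4 analyzes Phase 2. Section 5 bounds the size and proves the theorem. Appendix A builds the list that starts the recursion, and Appendix B proves two standard tools.

**Terminology.** The variables are indexed by $[m]=\{1,\dots,m\}$, with $m\ge4$. Logarithms have base 2. Lists may contain repetitions. For $R\subseteq[m]$, $1_R$ is the incidence vector of $R$, and $y_R$ is the vector $y$ with its coordinates outside $R$ set to 0.

A *system* on $Z\subseteq[m]$ is a matrix $T(x)$ with one row
$$v_j-x_ju_j$$
for each $j\in Z$. Here $u_j,v_j$ are complex row vectors, all of one length. The *loss* of $T$ at a point $\xi$ is $\operatorname{rank}T(x)-\operatorname{rank}T(\xi)$. The first rank is taken over the field of rational functions.

A list $\mathcal H\subseteq\mathbb Z^m$ is *$\varepsilon$-good* if every system, on every set $Z$, has loss at most $\varepsilon|Z|$ at some point of $\mathcal H$. It is essential that the bound is proportional to $|Z|$ and not to $m$. The list $\{0\}$ is 1-good. If $\varepsilon<1/m$, an $\varepsilon$-good list attains the rank of every system.

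We use two reductions.

- Additional constant rows can be *eliminated*. Passing to the quotient by their span gives a system with the same loss at every point.
- A system is *regular* if it is square and $\det T(x)\ne0$. Its loss is then its corank. The loss of any system is at most that of a largest regular submatrix. So to prove that a list is good it suffices to consider regular systems.

## 2 The approach

The *curve* of a list $\mathcal H=(\xi^1,\dots,\xi^h)$ is the vector $\gamma(t)$ of polynomials of degree less than $h$ with $\gamma(i)=\xi^i$ for all $i$. Let $F=\mathbb C(t)$. Substituting a number for $t$ cannot increase a rank. So if $\mathcal H$ is $\varepsilon$-good, its curve has the following property.

**(G)** Every system $T$ on any set $Z$ has loss at most $\varepsilon|Z|$ at the point $\gamma\in F^m$.

Thus one point serves all systems at once.

A *$(p,\delta)$-sampler* is a list of subsets of $[m]$ whose uniformly random member $R$ satisfies
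$$\Pr[j\in R]=p,\qquad \Pr[j,l\in R]\le(1+\delta)p^2\quad(j\ne l).$$
For $p_0,\delta\in(0,1]$, Lemma B.2 constructs one with $p_0/2\le p\le p_0$ and with $O\big((\log m/(\delta p_0))^3\big)$ members.

Fig. 1 gives the construction.

> **procedure** *refine*$(\mathcal H,\varepsilon,\mathcal H',b)$
>
> /\* $\mathcal H$ is $\varepsilon$-good, $\mathcal H'$ is $b^{-3}$-good, $b\ge1$, $\varepsilon b^2\le1$ \*/
>
> 1. $\gamma\gets$ the curve of $\mathcal H$
> 2. /\* Phase 1 \*/ $\mathcal R\gets$ the sampler for $p_0=\varepsilon b^2$, $\delta=b^{-2}$
> 3. /\* Phase 2 \*/ **return** all points $\gamma(t_0)+\xi_{R_1\cup R_2}$ with $R_1,R_2\in\mathcal R$, $\xi\in\mathcal H'$, $t_0\in\{1,\dots,\lceil|\mathcal H|b/\varepsilon\rceil\}$
>
> **main program**
>
> 1. $\tau\gets2^{\lceil\sqrt{\log\log m}\,\rceil}$; $N\gets48$; $\mathcal H\gets$ the $2^{-48}$-good list of Appendix A
> 2. **while** $N\le\log m$ **do** a *stage*:
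>    - $\mathcal H'\gets\mathcal H$; $g\gets N/4$
>    - **repeat** $4(\tau-1)$ times: $\mathcal H\gets$ *refine*$(\mathcal H,2^{-N},\mathcal H',2^{g+4})$; $N\gets N+g$
> 3. **return** $\mathcal H$
>
> **Figure 1.** The construction of the hitting set.

We will show that *refine* returns a $(9\varepsilon/b)$-good list. Phase 1 selects about an $\varepsilon b^2$ fraction of the variables. Leaving those free reduces the loss to $O(\varepsilon|Z|/b)$. Phase 2 gives them values. Since there are few of them it can use a list $\mathcal H'$ of much lower accuracy.

The analysis uses two facts about rank. The first is the effect of a small perturbation, and the second is the cost of fixing a parameter.

**Lemma 2.1.** *Let $W,W'$ be matrices of the same shape over a field, and let $s$ be an indeterminate. Let $\rho$ be the rank of the bilinear form $(\psi,\phi)\mapsto\psi W'\phi$, for $\psi$ in the left kernel and $\phi$ in the right kernel of $W$. Then*
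$$\operatorname{rank}(W+sW')\ge\operatorname{rank}W+\rho.$$
*If $W$ is square with corank $\kappa$, then $s^{2\kappa-\rho}$ divides $\det(W+sW')$.*

**Proof:** Change bases so that $W=\operatorname{diag}(I,0)$ and the lower right block of $W'$ is $\operatorname{diag}(I_\rho,0)$. Work with power series in $s$. The upper left block of $W+sW'$ is invertible, and its Schur complement is $s\operatorname{diag}(I_\rho,0)+O(s^2)$. This has rank at least $\rho$. In the square case $\rho$ of its rows are divisible by $s$, and the other $\kappa-\rho$ by $s^2$. $\Box$

**Lemma 2.2.** *Let $W(t)$ have $n$ rows, with entries that are polynomials of degree at most $D$ over a field of characteristic zero. For any integer $M\ge1$, some $t_0\in\{1,\dots,M\}$ has*
$$\operatorname{rank}W(t_0)\ge\operatorname{rank}W(t)-nD/M.$$

**Proof:** Take a nonzero minor of maximum order. Its degree is at most $nD$. If the rank drops by $d$ at $t_0$, then $t_0$ is a root of multiplicity at least $d$. So the $M$ drops sum to at most $nD$. $\Box$

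## 3 Phase 1 via weighted matroid intersection

Throughout this section $\gamma$ satisfies (G), $T$ is a regular system on $Z$, and $n=|Z|$. Section 3.1 defines the levels. Section 3.2 shows that they have no bottlenecks. Section 3.3 samples them.

### 3.1 The levels

Set $w_j=v_j-\gamma_ju_j\in F^n$. Then $T(\gamma+y)$ has rows $w_j-y_ju_j$. For $\alpha\subseteq Z$ let $B(\alpha)$ consist of the vectors $u_j$ for $j\in\alpha$ and $w_j$ for $j\notin\alpha$. Expanding by rows gives
$$\det T(\gamma+y)=\sum_{\alpha\subseteq Z}\pm\det B(\alpha)\prod_{j\in\alpha}y_j.\tag{3.1}$$
So some $B(\alpha)$ is a basis of $F^n$. Fix such an $\alpha$ of minimum size, and let $\mu=|\alpha|$.

This choice solves a weighted matroid intersection problem on the $2n$ elements $u_j,w_j$. The first matroid is linear independence over $F$. The second allows one element of each pair $u_j,w_j$. Each $u_j$ weighs 1 and each $w_j$ weighs 0.

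We use Frank's weight splitting theorem [Fr]: if $B$ is a minimum weight common base of two matroids for integer weights $c$, then $c=c_1+c_2$ for integer weights $c_1,c_2$ such that $B$ is a minimum $c_i$-weight base of the $i$th matroid, $i=1,2$.

**Lemma 3.1.** *There are integers $\lambda_j$, $j\in Z$, with the following property. Give $u_j$ height $\lambda_j$ and $w_j$ height $\lambda_j-1$. Then $B(\alpha)$ has minimum total height among all bases formed from these $2n$ vectors.*

**Proof:** Apply the theorem to $B=B(\alpha)$. In each pair, the element outside $B$ has $c_2$-weight at least that of the element in $B$. Lower it until the two are equal, and raise its $c_1$-weight by the same amount. $B$ remains a minimum $c_1$-weight base. Now $c_1(u_j)-c_1(w_j)=1$, so take $\lambda_j=c_1(u_j)$. $\Box$

*Level $i$* is the set $Z_i=\{j:\lambda_j=i\}$. Write $\alpha_i=\alpha\cap Z_i$ and $k_i=|\alpha_i|$. Let $V_h$ be the span of the vectors of height at most $h$.

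A *frame* is a pair $(\alpha^+,\alpha^-)$ of subsets of $Z$ that satisfies the following for every integer $h$.

**(F)** The vectors $u_j$, $j\in\alpha^+\cap Z_h$, together with the vectors $w_j$, $j\in Z_{h+1}\setminus\alpha^-$, form a basis of $V_h/V_{h-1}$.

A minimum height basis contains a basis of each $V_h$. So $(\alpha,\alpha)$ is a frame.

**Lemma 3.2.** *Let $(\alpha^+,\alpha^-)$ be a frame, $R\subseteq[m]$, and $I\subseteq\alpha^+\cap\alpha^-\cap R$. Then $T(\gamma+y_R)$ has corank at most $|\alpha^+\setminus I|$.*

**Proof:** By (F), the vectors $u_j$, $j\in\alpha^+$, and $w_j$, $j\notin\alpha^-$, form a basis of $F^n$. Discard the $u_j$ with $j\notin I$. Since $I\subseteq\alpha^-$, the remaining vectors have distinct indices. They have a nonzero minor of order $n-|\alpha^+\setminus I|$. Up to sign, that minor is the coefficient of $\prod_{j\in I}y_j$ in the corresponding minor of $T(\gamma+y_R)$. $\Box$

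So our task is to move most of the frame into $R$. Call level $i$ *intact* in a frame if $\alpha^+\cap Z_i=\alpha^-\cap Z_i=\alpha_i$. An intact level has two matroids on $Z_i$, defined by the spaces
$$P=V_i\big/\big(V_{i-1}+\operatorname{span}\{w_l:l\in Z_{i+1}\setminus\alpha^-\}\big),$$
$$\Psi=\Big\{\psi\in F^{Z_i}:\ \sum_{j\in Z_i}\psi_jw_j\in V_{i-2}+\operatorname{span}\{u_l:l\in\alpha^+\cap Z_{i-1}\}\Big\}.$$
The matroid $M^+$ is represented by the images of the $u_j$ in $P$. The matroid $M^-$ is represented by the coordinate functions $\psi\mapsto\psi_j$ on $\Psi$. Their rank functions are $r^+$ and $r^-$.

Condition (F) for $h=i$ says that $\alpha_i$ is a base of $M^+$. The matroid $M^-$ is dual to the matroid of the vectors $w_j$, $j\in Z_i$, taken modulo the subspace in the definition of $\Psi$. So (F) for $h=i-1$ says that $\alpha_i$ is a base of $M^-$. In particular $\dim P=\dim\Psi=k_i$. The same reasoning gives an exchange property.

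**(X)** Replacing $\alpha^+\cap Z_i$ by any base of $M^+$, and $\alpha^-\cap Z_i$ by any base of $M^-$, gives another frame.

Condition (F) for $h$ involves only levels $h$ and $h+1$. So (X) can be applied simultaneously to any intact levels of the same parity.

### 3.2 Properties of the levels

The next lemma is where (G) enters.

**Lemma 3.3.** *Let level $i$ be intact. Every partition of $Z_i$ into sets $X^+,X^-,S$ satisfies*
$$r^+(X^+)+r^-(X^-)+\varepsilon|S|\ge k_i.$$

**Proof:** We construct a system on $S$ whose loss at $\gamma$ is at least $k_i-r^+(X^+)-r^-(X^-)$. The lemma then follows from (G).

Let $E\subseteq\mathbb C^n$ be spanned by the vectors $u_j,v_j$ for which $\lambda_j<i$ or $j\in X^+$. Let $T_S$ have the rows $v_j-x_ju_j$, $j\in S$, taken modulo $E$. Its coefficients are complex numbers, so it is a system. Over $F$, the space $E$ is also spanned by the corresponding vectors $u_j,w_j$.

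We first find right kernel vectors of $T_S(\gamma)$. Let $\Phi'$ be the space of linear functions on $P$ that vanish on $u_j$ for all $j\in X^+$. It has codimension $r^+(X^+)$ in the dual of $P$. Regard $\phi\in\Phi'$ as a function on $V_i$, and extend it to $F^n$ by a fixed linear rule. It vanishes on $V_{i-1}$. Hence it vanishes on $u_j$ whenever $\lambda_j<i$, and on $w_j$ whenever $\lambda_j\le i$. So $\phi$ vanishes on $E$ and on every $w_j$, $j\in S$. That is, $\phi$ lies in the right kernel of $T_S(\gamma)$.

Next we find left kernel vectors. Let $\Psi'$ consist of the $\psi\in\Psi$ that vanish on $X^-$. It has codimension $r^-(X^-)$ in $\Psi$. The subspace in the definition of $\Psi$ is spanned by vectors from levels below $i$, so it lies in $E$. The vectors $w_j$, $j\in X^+$, also lie in $E$. Thus $\sum_{j\in S}\psi_jw_j\in E$. That is, the restriction of $\psi$ to $S$ lies in the left kernel of $T_S(\gamma)$.

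Now consider the bilinear form
$$(\psi,\phi)\mapsto\sum_{j\in\alpha_i}\psi_j\,\phi(u_j)$$
on $\Psi$ and the dual of $P$. It is nondegenerate, because $\alpha_i$ is a base of both matroids. So its restriction to $\Psi'\times\Phi'$ has rank at least $k_i-r^+(X^+)-r^-(X^-)$. In that restriction only the terms with $j\in S$ are nonzero.

Apply Lemma 2.1 to $T_S(\gamma-s1_\alpha)$. Its rank exceeds that of $T_S(\gamma)$ by at least the rank of the restricted form. The rank of $T_S(x)$ is no smaller, which gives the desired loss. $\Box$

Recall that the *base polytope* of a matroid is the convex hull of the incidence vectors of its bases.

**Corollary 3.4.** *We have $\mu\le\varepsilon n$. Furthermore, for any intact level $i$ there is a vector $z$ in the base polytopes of both $M^+$ and $M^-$ with $z_j\le\varepsilon$ for all $j$.*

**Proof:** All levels are intact in the frame $(\alpha,\alpha)$. Taking $S=Z_i$ gives $k_i\le\varepsilon|Z_i|$. Sum over $i$.

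For the second part use Edmonds' polymatroid intersection theorem [E70]. It gives the following formula. Among vectors $z$ that lie in both independence polytopes and have all $z_j\le\varepsilon$, the maximum of $\sum_jz_j$ is
$$\min\big(r^+(X^+)+r^-(X^-)+\varepsilon|S|\big),$$
the minimum being over all partitions of $Z_i$. (The independence polytope of $M^+$ intersected with the box is a polymatroid.) By Lemma 3.3 this maximum is $k_i$. So a maximizing $z$ lies in both base polytopes. $\Box$

### 3.3 Phase 1

A matroid represented over $F$ is also represented over $\mathbb C$: choose a value of $t$ that is not a pole of any entry or a root of any nonzero minor. So the next lemma applies to $M^+$ and $M^-$. We write $\|\cdot\|$ for the Frobenius norm and $z(X)$ for $\sum_{j\in X}z_j$.

**Lemma 3.5.** *Let $M^+,M^-$ be matroids of rank $k$ on a set $Y\subseteq[m]$, both representable over $\mathbb C$. Suppose their base polytopes share a vector $z$ with all $z_j\le\varepsilon$. Draw $R$ from a $(p,\delta)$-sampler, and let $\nu(R)$ be the maximum size of a common independent subset of $R\cap Y$. Then*
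$$\mathbb E[k-\nu(R)]\le3k\sqrt{\varepsilon/p+\delta}.$$

**Proof:** Fix $\theta>0$. By Lemma B.1, $M^+$ is represented by vectors $e_j\in\mathbb C^k$, of length 1 except for loops, with
$$\Big\|\sum_jz_je_je_j^*-I\Big\|\le\theta.$$
Loops have $z_j=0$. Let $\tilde z_j=z_j/p$ for $j\in R$, and $\tilde z_j=0$ otherwise. Then
$$\mathbb E\Big\|\sum_j(\tilde z_j-z_j)e_je_j^*\Big\|^2=\sum_{j,l}z_jz_l\Big(\frac{\Pr[j,l\in R]}{p^2}-1\Big)|e_j^*e_l|^2 .$$
The terms with $j=l$ sum to at most $\sum_jz_j^2/p\le k\varepsilon/p$. The others sum to at most $\delta\|\sum_jz_je_je_j^*\|^2\le\delta(\sqrt k+\theta)^2$. So the matrix $D^+=\sum_j\tilde z_je_je_j^*-I$ satisfies
$$\mathbb E\|D^+\|\le\theta+\sqrt{k\varepsilon/p+\delta(\sqrt k+\theta)^2}.\tag{3.2}$$
Define $D^-$ from $M^-$ in the same way. It also satisfies (3.2).

Taking the trace gives $\tilde z(Y)\ge k-\sqrt k\,\|D^+\|$. For $X\subseteq Y$ let $\Pi$ be the orthogonal projection onto the span of the $e_j$, $j\in X$. Then
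$$\tilde z(X)\le\operatorname{tr}\big(\Pi(I+D^+)\big)\le r^+(X)+\sqrt k\,\|D^+\|.$$
The analogous bound holds for $M^-$.

By the matroid intersection theorem [E70], $R\cap Y$ has a partition $X^+,X^-$ with $\nu(R)=r^+(X^+)+r^-(X^-)$. Since $\tilde z(Y)=\tilde z(X^+)+\tilde z(X^-)$, we get
$$k-\nu(R)\le\sqrt k\,\big(2\|D^+\|+\|D^-\|\big).$$
Take expectations, use (3.2), and let $\theta$ tend to 0. $\Box$

**Proposition 3.6.** *Draw $R_1,R_2$ independently from the sampler $\mathcal R$ of Fig. 1, and let $R=R_1\cup R_2$. The expected corank of $T(\gamma+y_R)$ is at most $6\varepsilon n/b$.*

**Proof:** The sampler has $p\ge\varepsilon b^2/2$ and $\delta=b^{-2}$. So $3\sqrt{\varepsilon/p+\delta}\le3\sqrt3/b<6/b$.

Start with the frame $(\alpha,\alpha)$. For each even $i$ choose a largest set $I_i\subseteq R_1\cap Z_i$ that is independent in both matroids of level $i$. Extend it to a base of $M^+$ and, separately, to a base of $M^-$. Apply (X) to all even levels.

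The odd levels are still intact. Their matroids in the new frame depend on $R_1$ but not on $R_2$. Treat them the same way, using $R_2$.

Corollary 3.4 and Lemma 3.5 give $\mathbb E[k_i-|I_i|]\le6k_i/b$ for every $i$. For odd $i$ they are applied conditionally on $R_1$. The final frame has $|\alpha^+|=\mu$, and $I=\bigcup_iI_i$ lies in $\alpha^+\cap\alpha^-\cap R$. By Lemma 3.2 the expected corank is at most $6\mu/b\le6\varepsilon n/b$. $\Box$

## 4 Phase 2

It remains to replace $t$ and $y_R$ by numbers.

**Proposition 4.1.** *Procedure refine returns a $(9\varepsilon/b)$-good list. Its length is at most $|\mathcal H|\,|\mathcal H'|\,(\log m/\varepsilon)^{O(1)}$.*

**Proof:** Let $T$ be a regular system on $Z$, with $n=|Z|$. For $R$ as in Proposition 3.6 we have $\mathbb E|R\cap Z|\le2\varepsilon b^2n$. So some choice of $R_1,R_2$ has
$$\operatorname{corank}T(\gamma+y_R)+b^{-3}|R\cap Z|\le8\varepsilon n/b.$$
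Fix this choice.

Apply Lemma 2.2 over the field $\mathbb C(y)$, with $D=|\mathcal H|$ and $M=\lceil|\mathcal H|b/\varepsilon\rceil$. It gives a value $t_0$ that increases the corank by at most $\varepsilon n/b$.

In $T(\gamma(t_0)+y_R)$ the rows outside $R$ are constant. Eliminating them leaves a system on $R\cap Z$ in the variables $y$. Some $\xi\in\mathcal H'$ has loss at most $b^{-3}|R\cap Z|$ for that system. Altogether $T$ has corank at most $9\varepsilon n/b$ at the point $\gamma(t_0)+\xi_R$.

The list has $M|\mathcal R|^2|\mathcal H'|$ points. The bound on its length follows from $b\le1/\varepsilon$ and $|\mathcal R|=O((\log m/\varepsilon)^3)$. $\Box$

## 5 The size of the list

Let $\Lambda=\log\log m$. Each stage of Fig. 1 multiplies $N$ by $\tau$. So stage $r$, for $r=0,1,\dots$, begins with $N=N_r=48\tau^r$.

**Correctness.** We claim that $\mathcal H$ is always $2^{-N}$-good. This holds initially by Proposition A.2.

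In stage $r$ we have $g=N_r/4$ and $b=2^{g+4}$. Since $N_r\ge48$, we get $3(g+4)\le N_r\le N$. Hence $\mathcal H'$ is $b^{-3}$-good, and $2^{-N}b^2\le1$. So Proposition 4.1 applies, and $9\cdot2^{-N}/b\le2^{-(N+g)}$ proves the claim.

At the end $2^{-N}<1/m$. So the final list attains the rank of every system.

**Length.** Let $A_r$ be the logarithm of the length of $\mathcal H$ when $N=N_r$. Proposition A.2 gives $A_0=O(\Lambda)$. Proposition 4.1 gives
$$A_{r+1}\le4\tau A_r+O\big(\tau(N_{r+1}+\Lambda)\big).$$
Dividing by $N_{r+1}=\tau N_r$,
$$A_{r+1}/N_{r+1}\le4A_r/N_r+O(\tau\Lambda).$$
Therefore $A_r=O(4^r\tau\Lambda N_r)$.

The program stops with $r\le\lceil\sqrt\Lambda\,\rceil$ and $N_r=O(\tau\log m)$. So the final list has
$$\log|\mathcal H|=O(4^r\tau^2\Lambda\log m)=2^{O(\sqrt\Lambda)}\log m .$$

**Time.** Consider a list of length $h$ and an integer $t_0>h$. The coefficient of $\xi^i$ in $\gamma(t_0)$ is
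$$\pm\binom{t_0-1}{i-1}\binom{t_0-i-1}{h-i},$$
an integer of absolute value at most $4^{t_0}$. So all our points are integral. Each step adds to their bit length an amount polynomial in the length of the new list. The total time is thus polynomial in $m$ and the length of the final list.

**General matrices.** Let $T(x)$ have the form (1.1). Its entries generate a finitely generated field of characteristic zero, which embeds in $\mathbb C$. Form the matrix whose first block of rows is $(A\ \ a_1\cdots a_m)$, followed by the rows
$$(-x_jb_j^{\mathsf T}\ \ \ 1_{\{j\}}),\qquad j\in[m].$$
At every point its rank is $m+\operatorname{rank}T$. Eliminating the first block gives a system with the same loss as $T$. This completes the proof of our result.

**Theorem 5.1.** *Given $m$, a list $\mathcal H\subseteq\mathbb Z^m$ with the following property can be constructed deterministically in time $m^{2^{O(\sqrt{\log\log m})}}$. For every matrix $T(x)=A+\sum_{j=1}^mx_ja_jb_j^{\mathsf T}$, of any dimensions, over any field of characteristic zero, some $\xi\in\mathcal H$ has $\operatorname{rank}T(\xi)=\operatorname{rank}T(x)$.*

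The maximum size of a set that is independent in two matroids, represented by vectors $a_j$ and $b_j$, equals the rank of $\sum_jx_ja_jb_j^{\mathsf T}$ [L89]. Bipartite matching is the case where $a_j$ and $b_j$ are the unit vectors of the two ends of edge $j$.

**Corollary 5.2.** *For bipartite matching on $m$ edges, and for linear matroid intersection on $m$ elements in characteristic zero, the optimum size is $\max_{\xi\in\mathcal H}\operatorname{rank}\sum_j\xi_ja_jb_j^{\mathsf T}$. The list $\mathcal H$ depends only on $m$.*

The list can also be made to work at almost all of its points. Let $\gamma$ be its curve. Every minor of (1.1) is multilinear in $x$, so it has degree less than $m|\mathcal H|$ on $\gamma$. Hence fewer than $m|\mathcal H|$ values of $t$ fail to attain the rank. So for any $\eta>0$, an oblivious choice using
$$2^{O(\sqrt{\log\log m})}\log m+\log(1/\eta)$$
random bits attains the rank with probability at least $1-\eta$.

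The obstacle to covering general graphs appears in Lemma 3.3. That proof removes every variable that is inactive on the left kernel or on the right kernel. In a Tutte matrix, the edges inside a blossom have no first order effect but are active on both kernels. So they cannot be removed in this way.

## Appendix A. Analysis of the starting list

We need a $2^{-48}$-good list with only $(\log m)^{O(1)}$ points. The first lemma handles repairs that use a single variable. Its implied constants depend on $\beta$.

**Lemma A.1.** *For each $\beta\in(0,1]$ there is a constant $c\in(0,\beta/2]$ and an explicit list $\mathcal S$ of $(\log m)^{O(1)}$ subsets of $[m]$ with the following property. Suppose the matrix*
$$Q(y)=\sum_{j\in Z}y_j\,q_jp_j^{\mathsf T},$$
*with vectors $q_j,p_j$ over $F$, has rank at least $\beta|Z|$. Then $Q(1_R)$ has rank at least $c|Z|$ for some $R\in\mathcal S$.*

**Proof:** Let $n=|Z|$. Repeatedly remove a maximal independent set from the vectors $q_j$, and number these sets $1,2,\dots$. Zero vectors get the number $\infty$. The $r$th set has at most $n/r$ elements, and it spans all vectors with larger numbers. Do the same for the $p_j$.

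Let $\iota(j)$ be the larger of the two numbers given to $j$. For every $r$ and $y$, the terms of $Q(y)$ with $\iota(j)>r$ sum to a matrix of rank at most $2n/r$.

Set $h=r_0=\lceil8/\beta\rceil$ and $r_{i+1}=\lceil1024/\beta^2\rceil\,r_i$. For some $i<h$, at most $\beta n/8$ indices have $r_i<\iota(j)\le r_{i+1}$. Let $r=r_i$ and $L=\{j:\iota(j)\le r\}$. Since $\beta n\le|L|+2n/r$, we have $|L|\ge3\beta n/4$.

Draw $R$ from the sampler with $p_0=\beta/(64r)$ and $\delta=1$. We show that $R\cap L$ is nearly independent in the matroid of the $q_j$.

The set $L$ is covered by $r$ independent sets. So $1_L/r$ is dominated by a point of the base polytope. Lemma B.1 then gives a complex representation by vectors $e_j$, of length 1 for $j\in L$, with
$$\sum_{j\in L}e_je_j^*\preceq2rI.$$
Let $G$ be the Gram matrix of the $e_j$, $j\in R\cap L$. The nullity of $R\cap L$ is the multiplicity of the eigenvalue $-1$ of $G-I$. So it is at most $\|G-I\|^2$. Its expectation is at most
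$$2p^2\sum_{j,l\in L}|e_j^*e_l|^2\le4p^2rn.$$
The same bound holds for the matroid of the $p_j$.

By Sylvester's rank inequality, the terms of $Q$ indexed by $R\cap L$ sum to a matrix of rank at least $|R\cap L|$ minus the two nullities. Accounting for the other terms, and using $\beta/(128r)\le p\le\beta/(64r)$, we get
$$\mathbb E\operatorname{rank}Q(1_R)\ \ge\ \frac{3p\beta n}4-8p^2rn-\frac{p\beta n}8-\frac{2n}{r_{i+1}}\ \ge\ \frac{p\beta n}2-\frac{\beta^2n}{512r}\ \ge\ \frac{\beta^2n}{512r}.$$
Let $\mathcal S$ be the union of the samplers for $i=0,\dots,h-1$, and take $c=\beta^2/(512r_h)$. $\Box$

**Proposition A.2.** *There is an explicit $2^{-48}$-good list with $(\log m)^{O(1)}$ points.*

**Proof:** Take $c$ and $\mathcal S$ from Lemma A.1 with $\beta=2^{-49}$. Suppose $\mathcal H$ is $\varepsilon$-good, where $2^{-48}\le\varepsilon\le1$, and let $\gamma$ be its curve. Form all points $\gamma(t_0)+s_01_R$ with
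$$R\in\mathcal S\cup\{\emptyset\},\qquad1\le t_0\le\lceil4|\mathcal H|/c\rceil,\qquad1\le s_0\le\lceil4/c\rceil,$$
where $t_0,s_0$ are integers. We show that this list is $(\varepsilon-c/2)$-good. Starting from $\{0\}$, a constant number of such steps then proves the proposition.

Let $T$ be a regular system on $Z$, with $n=|Z|$. Let $\kappa\le\varepsilon n$ be the corank of $T(\gamma)$. We claim that some $R$ makes the corank of $T(\gamma+s1_R)$ at most $(\varepsilon-c)n$, where $s$ is an indeterminate.

*Case $\kappa\le3\varepsilon n/4$.* Take $R=\emptyset$, noting that $c\le\varepsilon/4$.

*Case $\kappa>3\varepsilon n/4$.* Apply Lemma 2.1 to $T(\gamma+sy)$ over the field $F(y)$. The bilinear form in that lemma is $-\sum_jy_j\psi_j\,\phi(u_j)$. In bases of the two kernels it is a matrix $Q(y)$ of the type in Lemma A.1. Let $\rho$ be its rank.

By (3.1), $\det T(\gamma+sy)$ has order exactly $\mu$ in $s$. So Lemma 2.1 and Corollary 3.4 give
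$$\rho\ge2\kappa-\mu\ge\varepsilon n/2\ge\beta n.$$
Lemma A.1 provides $R$ with $\operatorname{rank}Q(1_R)\ge cn$. A second application of Lemma 2.1 shows that $T(\gamma+s1_R)$ has corank at most $\kappa-cn$. This proves the claim.

Finally fix $t$ and then $s$ by Lemma 2.2. Each increases the corank by at most $cn/4$. $\Box$

## Appendix B. Scaling and sampling

The first lemma is a form of the theorem of Barthe and Forster [B, Fo]. We include a proof for complex vectors and for points on the boundary of the polytope.

**Lemma B.1.** *Let a matroid of rank $k$ be representable over $\mathbb C$. Let $z$ lie in its base polytope, and let $\theta>0$. The matroid has a representation by vectors $e_j\in\mathbb C^k$, of length 1 except for loops, with $\|\sum_jz_je_je_j^*-I\|\le\theta$.*

**Proof:** Delete the loops, and take any representation $p_j\in\mathbb C^k$. For a real vector $\sigma$ define
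$$X(\sigma)=\sum_j\exp(\sigma_j)\,p_jp_j^*,\qquad f(\sigma)=\ln\det X(\sigma)-\sum_jz_j\sigma_j.$$
By the Cauchy–Binet formula, $\det X(\sigma)=\sum_Bc_B\exp(\sigma(B))$. The sum is over the bases $B$, and every $c_B$ is positive. Since $z$ is a convex combination of bases, some $B$ has $\sigma(B)\ge\sum_jz_j\sigma_j$. So $f\ge\min_B\ln c_B$.

A smooth function that is bounded below has points of arbitrarily small gradient. (Minimize $f(\sigma)+\eta|\sigma|^2$ and let $\eta$ tend to 0.) Take such a point, and let $e_j$ be the unit vector in the direction of $X^{-1/2}p_j$. Put $z'_j=\exp(\sigma_j)\,p_j^*X^{-1}p_j$. Then
$$\sum_jz'_je_je_j^*=I,\qquad\partial f/\partial\sigma_j=z'_j-z_j.$$
So the norm in the lemma is at most $\sum_j|z'_j-z_j|$, which can be made less than $\theta$. $\Box$

**Lemma B.2.** *For $p_0,\delta\in(0,1]$ there is an explicit $(p,\delta)$-sampler with $p_0/2\le p\le p_0$ and $O\big((\log m/(\delta p_0))^3\big)$ members.*

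**Proof:** Let $d=\lceil\log m\rceil$ and $s=\lceil d/\delta\rceil$. Take a prime $q$ with $s/p_0\le q\le2s/p_0$, and set $p=s/q$. Let $g_j$ be the polynomial over $\mathbb F_q$ whose coefficients are the $d$ binary digits of $j-1$. For each triple $(a_0,a_1,a_2)\in\mathbb F_q^3$ take the set
$$R=\{\,j:\ a_1g_j(a_0)+a_2\in\{0,\dots,s-1\}\,\}.$$
Each $j$ lies in $R$ with probability $p$. For $j\ne l$ we have $g_j(a_0)=g_l(a_0)$ with probability at most $d/q$. For any other $a_0$ the events $j\in R$ and $l\in R$ are independent. So
$$\Pr[j,l\in R]\le p^2+pd/q=(1+d/s)p^2\le(1+\delta)p^2.\qquad\Box$$
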